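\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\be}{\mathbf e}
\newcommand{\bN}{\mathbf N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{[\![\,#1\,]\!]}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
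\title[Droplets that slide forever]{Droplets that slide forever:
non-convergence for a thin film equation without slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equation $h_t=-(h^3h_{xxx})_x-(h^3h_x)_x$ governs a viscous film that
hangs from a ceiling or coats a cylinder. It is a gradient flow with
polynomial coefficients. We prove that its bounded solutions need not
converge to a steady state.

For every period $X>2\pi$ and every fluid volume we construct smooth positive
global solutions in which a droplet travels around the circle infinitely many
times. The distance covered is $c\log t+O(1)$, with $c$ determined by an
ordinary differential equation. The film thickness and the excess energy are
of exact order $t^{-2/3}$. The $\omega$-limit set is the whole circle of zero
contact angle droplets, and each such droplet is Liapunov unstable. The proof
uses no numerical input and no spectral stability hypothesis.
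\end{abstract}
\maketitle

\section{Introduction}

This article concerns the long time behavior of positive periodic solutions of
\begin{equation}\label{evolve}
h_t=-(h^3h_{xxx})_x-(h^3h_x)_x .
\end{equation}
The equation is the standard lubrication model for the Rayleigh--Taylor
instability of a film under a ceiling \cite{YH}, and it is Hammond's model
\cite{Ha} for a film on a cylinder. The cubic mobility expresses the no-slip
condition. It is the case $n=m=3$ of the power law family
$h_t=-(h^nh_{xxx})_x-\mathcal B(h^mh_x)_x$. Solutions of period $X$ conserve
their area $\int h\,dx$ and dissipate an energy:
\begin{equation}\label{diss}
\E(h)=\frac12\int_0^X(h_x^2-h^2)\,dx,\qquad
\frac{d}{dt}\E(h)=-\int_0^Xh^3(h_{xxx}+h_x)^2\,dx .
\end{equation}

\subsection*{Background and goals}
Laugesen and Pugh \cite{LP} asked which steady state a solution of a thin film
type equation will approach. They narrowed the possibilities by comparing
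energy levels, and left the stability of droplets as an open problem. For
(\ref{evolve}) with $X>2\pi$, their results show that the constant state is
unstable and that a zero contact angle droplet has lower energy. In their
simulations of the power law family \cite{LP2}, droplets appear to be strongly
attracting. Cheung and Chou \cite{CC} later proved energy stability theorems
for droplets, with an application to asymptotic stability. Burchard, Chugunova
and Stephens \cite{BCS} proved that positive solutions converge to a droplet
on a horizontal cylinder, where gravity fixes its position.

The energy (\ref{diss}) does not see the position of a droplet. So two
questions remain.
\begin{enumerate}
\item Does every bounded solution of (\ref{evolve}) converge to a steady state?
\item Does a solution that starts near a droplet stay near that droplet?
\end{enumerate}
For the Cahn--Hilliard equation the first answer is yes \cite{RH}, by the
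\L ojasiewicz--Simon method \cite{Si}. The classical non-convergent parabolic
gradient flows \cite{PR} rely on specially designed nonlinearities.

The fluid mechanics literature suggests a different picture for
(\ref{evolve}). Lister, Rallison, King, Cummings and Jensen \cite{L+} found
numerically, and explained by matched asymptotics, that a droplet can propel
itself by consuming the film ahead and depositing a thinner film behind.
Glasner \cite{Gl} derived reduced equations for such motion, and Dietze,
Picardo and Narayanan \cite{DPN} studied its onset. The mechanism used below
is theirs. To our knowledge it had not been proved that a solution of
(\ref{evolve}) slides in this way, even over a bounded distance.

\subsection*{A sketch of the results and the method}
We answer both questions in the negative.
\begin{itemize}
\item Theorem~\ref{edges}. There is exactly one matching pair of profiles for
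the front and rear edges of a moving droplet. The film behind is thinner than
the film ahead by a universal factor $\theta\in(0,1)$.
\item Theorem~\ref{main}. For each $X>2\pi$ there are positive solutions in
which the droplet slides forever over its own deposits, with sharp rates.
\item Corollary~\ref{cor}. These solutions do not converge, and they start
arbitrarily close to any given droplet.
\end{itemize}
The statements are in Section~\ref{results} and the proofs in
Sections~\ref{pf1}--\ref{pf2}.

There are two main difficulties. First, the droplet keeps meeting its own
trail, so errors written into the film do not die out. We measure them behind
the droplet and build them into the approximate solution before they reach the
front. Second, the linearization at the edges is not self-adjoint and its
spectrum is unknown. We show only that zero is not an eigenvalue. Unstable and
imaginary eigenvalues, with any Jordan structure, are then handled by working
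in a Gevrey class in time.

Three familiar ideas play a part: freezing a traveling wave \cite{BT},
stabilization by finite rank feedback \cite{Tr}, and the principle that slow
analytic forcing hardly excites fast oscillations \cite{Ne}.

\subsection*{Terminology}
Let $\T_X=\R/X\mathbb Z$, where $X=2\pi+\ell$ and $\ell>0$. The \emph{droplet}
of area $2\pi$ is the function on $\T_X$ given by
\[
Q(x)=1-\cos x\quad\text{on }D=[-2\pi,0],\qquad Q(x)=0\quad\text{on }I=[0,\ell].
\]
We write $A\asymp B$ if $A/B$ lies between two positive constants.

\section{Sliding droplets}\label{results}

\subsection{The two edges}
Suppose the droplet moves to the right with small speed $\delta^3$. Near each
edge one expects $h\approx\delta^2H(\xi)$, where $\delta\xi$ is the signed
distance from the edge and $H$ solves the Landau--Levich--Bretherton equation
\cite{LL,Br}. The two profiles must match the same parabola, as in
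\cite{L+,Gl}. The sign $+$ refers to the front edge and $-$ to the rear.

\begin{theorem}\label{edges}
There are unique positive numbers $b,h_+,h_-$ and unique positive smooth
functions $H_\pm$ on $\R$ such that
\begin{equation}\label{ode}
H_\pm^3H_\pm'''=H_\pm-h_\pm,\qquad H_\pm(\pm\infty)=h_\pm,\qquad
H_\pm=\tfrac12\xi^2+b+o(1)\ \text{ as }\xi\to\mp\infty .
\end{equation}
They satisfy $h_-<b<h_+$. In particular $\theta:=h_-/h_+\in(0,1)$.
\end{theorem}

\subsection{Perpetual sliding}
After moving a distance $\ell$, the front edge reaches film that was laid down
by the rear edge. So if $a$ is the position of the droplet, one expects
$\delta^2$ to be proportional to $\theta^{a/\ell}$. Together with
$da/dt=\delta^3$ this predicts logarithmic motion.

\begin{theorem}\label{main}
Let $X>2\pi$. For every sufficiently large $t_0$ there are a smooth positive
solution $h$ of (\ref{evolve}) on $\T_X\times[t_0,\infty)$, of area $2\pi$,
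and a smooth function $a(t)$, such that for all $t\ge t_0$
\begin{gather}
\Big|a(t)-\frac{2(X-2\pi)}{3\log(1/\theta)}\log\frac t{t_0}\Big|\le C,
\qquad \dot a(t)\asymp\frac1t,\label{m1}\\
\|h(\cdot,t)-Q(\cdot-a(t))\|_{H^1(\T_X)}\le Ct^{-1/2},\label{m2}\\
h(x,t)\asymp Q(x-a(t))+t^{-2/3},\qquad
\E(h(\cdot,t))-\E(Q)\asymp t^{-2/3}.\label{m3}
\end{gather}
The constants depend only on $X$. As $t\to\infty$, locally uniformly in $\xi$,
\begin{equation}\label{m4}
\dot a^{-2/3}h(a+\dot a^{1/3}\xi,t)\to H_+(\xi),\qquad
\dot a^{-2/3}h(a-2\pi+\dot a^{1/3}\xi,t)\to H_-(\xi).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Consider $h_t=-(h^3h_{xxx})_x-\mathcal B(h^3h_x)_x$ on $\T_X$, with
$\mathcal BX^2>4\pi^2$. Every $H^1$-neighborhood of a single zero contact
angle droplet contains smooth positive data of the same area whose solution is
global, bounded and positive, and whose $\omega$-limit set in $H^1$ consists
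of all translates of the droplet. In particular the droplet is Liapunov
unstable.
\end{corollary}

The condition $\mathcal BX^2>4\pi^2$ is exactly the condition for linear
instability of the flat film \cite{LP}.

\section{Proof of Theorem~\ref{edges}, and nondegeneracy}\label{pf1}

\subsection{Proof of Theorem~\ref{edges}}
We adapt the substitution that reduces $H^2H'''=1$ to Airy's equation
\cite{DW}. Put
\[
ds=d\xi/H,\qquad \psi=(h_\pm/H)^{1/2},\qquad \sigma=HH''-\tfrac12H'^2 .
\]
Then $\psi_s=-\frac12H'\psi$, and the differential equation in (\ref{ode}) is
equivalent to
\begin{equation}\label{sys}
\psi_{ss}+\tfrac12\sigma\psi=0,\qquad \sigma_s=1-\psi^2 .
\end{equation}
The function $\Theta=2\psi_s^2+\sigma(\psi^2-1)$ satisfies
$\Theta_s=-(1-\psi^2)^2$. The flat film is the equilibrium
$(\psi,\psi_s,\sigma)=(1,0,0)$. Its eigenvalues are the cube roots of unity.

The parabolic end in (\ref{ode}) corresponds to a finite value of $s$, say
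$s=0$, at which
\begin{equation}\label{ic}
\psi=0,\qquad 2\psi_s^2=h_\pm,\qquad\sigma=b .
\end{equation}
Conversely, suppose (\ref{ic}) holds. Since $\psi_{ss}(0)=0$, the function
$H=2s^{-2}+O(1)$ is meromorphic with no residue, and we may take
$\xi=-2/s+O(s)$. Thus $H-\frac12\xi^2$ is holomorphic in $1/\xi$ near $0$. Its
value there is $\lim\sigma=b$.

\emph{The rear edge.} The orbit must be one of the two branches of the
unstable manifold. One branch lies in the forward invariant set
$U=\{\psi>1,\psi_s>0,\sigma<0\}$ and never reaches $\psi=0$. On the other,
$\psi<1$, $\psi_s<0$ and $\sigma>0$ as long as $\psi>0$. There $\psi$ is
concave, so it reaches a simple zero. This determines $b>0$, $h_-$ and $H_-$.

\emph{The front edge.} Solve (\ref{sys}) for $s>0$ with $\psi(0)=0$,
$\psi_s(0)=p>0$ and $\sigma(0)=b$. The values of $p$ for which $\psi$ returns
to zero form an open set. So do those for which the orbit enters $U$ while
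$\psi$ is still positive. The two sets are disjoint. The first contains all
small $p$, because $\psi/p$ tends to an oscillatory Airy function as $p\to0$.
The second contains all large $p$, because
$p^{-1/2}(\psi,\sigma)(p^{-1/2}s)\to(s,-s^3/3)$ in $C^1_{\rm loc}$ as
$p\to\infty$. Choose $p$ in neither set.

For this $p$ we have $\Theta\ge0$ throughout. Otherwise
$\sigma(\psi^2-1)<0$ from some point on. If then $\sigma>0$ and $\psi<1$, the
function $\sigma$ increases and $\psi$ must vanish. If $\sigma<0$ and
$\psi>1$, then $\psi_{ss}\ge c>0$ and the orbit enters $U$.

Hence $\sigma_s=1-\psi^2$ is square integrable and the solution is global. On
the intervals $[n,n+1]$ we have $\psi\to1$ in $L^2$, and the oscillation of
$\sigma$ tends to zero. Testing the first equation of (\ref{sys}) with a bump
function gives $\sigma\to0$, and then $(\psi,\psi_s)\to(1,0)$. This gives
$H_+$, with $h_+=2p^2$.

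Let $p_1>p_2$ give two positive solutions. As long as $\psi_1>\psi_2$ we have
$\sigma_1<\sigma_2$, so that
$(\psi_2^2(\psi_1/\psi_2)_s)_s=\frac12(\sigma_2-\sigma_1)\psi_1\psi_2>0$.
Hence $\psi_1/\psi_2$ increases from $p_1/p_2$ and cannot tend to $1$. This
proves uniqueness. Finally, $\Theta(0)=h_\pm-b$ and $\Theta=0$ at the flat
film. Monotonicity of $\Theta$ gives $h_-<b<h_+$.\qed

\medskip
The functions $H_\pm$ extend holomorphically to a region
\[
\Sigma=\{|\Im\xi|<c(1+|\Re\xi|)\},
\]
and $H_\pm-h_\pm$ decays exponentially at the flat end of $\Sigma$. At the
parabolic end the extension was found above. At the flat end, apply Gronwall's
inequality on vertical segments and take $c$ small.

\subsection{Nondegeneracy}
Write $V=H^2H'''=1-h_\pm/H$ for $H=H_\pm$.

\begin{lemma}\label{nondeg}
Let $\mu,c_0,c_1\in\R$. Suppose $v_+$ and $v_-$ each satisfy
\[
H^3v'''+(3V-1)v+\mu HV=\text{const},\qquad
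v_\pm=c_0+c_1\xi+o(1)\ \text{ as }\xi\to\mp\infty .
\]
Suppose also that $v_+(+\infty)=0$, and that $v_-=O(e^{\kappa|\xi|})$ at
$-\infty$ with $\kappa<1/(2h_-)$. Then $\mu=0$ and $v_\pm=c_1H_\pm'$.
\end{lemma}

\begin{proof}
The operator $\mathcal A=H^3\partial^3+3V-1$ maps $H'$, $H-\xi H'$ and
$2H-\xi H'$ to $0$, $-h_\pm$ and $3HV-2h_\pm$ respectively. Put
$\tilde v=v-c_1H'+\frac\mu3(2H-\xi H')$. Then $\mathcal A\tilde v_\pm$ is
constant, and $\tilde v_\pm$ have the same finite limit at their parabolic
ends.

On the rear edge, two solutions of $\mathcal Av=0$ grow like
$e^{|\xi|/(2h_-)}$ at $-\infty$, and these are excluded. So $\tilde v_-$ is a
combination of $H'$ and $H-\xi H'$. At $+\infty$ they behave like $\xi$ and
$-\xi^2/2$. Hence $\tilde v_-=0$, and so $\tilde v_+(-\infty)=0$.

Let $\dot H$ be the derivative with respect to $p$, at fixed $\xi$, of the
shooting family above, with $h_+=2p^2$. Then $\mathcal A\dot H=-4p$ and
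$\dot H(-\infty)=0$. A solution of $\mathcal Av=0$ that tends to $0$ at
$-\infty$ vanishes, since $v'''=O(\xi^{-6})v$. Thus $\tilde v_+$ is a multiple
of $\dot H$.

We claim that $\dot H$ is unbounded. By (\ref{sys}), the function
$r=\partial_p\log\psi$, taken at fixed $s$, satisfies $r(0)=1/p$ and
$(\psi^2r_s)_s=\psi^2\int_0^s\psi^2r$. So $r\to\infty$. The function
$Z=\partial_p\xi$ satisfies
\[
Z_s=2H(1/p-r)=\dot H+H'Z .
\]
Since $H'$ decays exponentially, boundedness of $\dot H$ would make $Z_s$
bounded. This proves the claim. But $\tilde v_+(+\infty)=2\mu h_+/3$ is
finite. Hence $\tilde v_+=0$ and $\mu=0$.
\end{proof}

\section{The linearized problem at the edges}\label{lim}

Let $\Xi$ be the disjoint union of two lines $\Xi_\pm$, carrying the functions
$H_\pm$, and let $\ip\cdot\cdot$ be the $L^2(\Xi)$ pairing. Call
$\{\pm\xi\ge0\}$ the \emph{film side} and the rest the \emph{drop side}. Fix
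the following functions on $\Xi$.
\begin{itemize}
\item $\rho=1$ on the film side and $\rho=1+|\xi|$ on the drop side. Thus
$H\asymp\rho^2$.
\item $\chi$ is smooth and monotone, with $\chi=1$ for $\pm\xi\ge-1$ and
$\chi=0$ for $\pm\xi\le-2$.
\item $\xi_*$ is smooth and monotone, with $\xi_*=0$ on the drop side and
$\xi_*=|\xi|$ for $\pm\xi\ge1$.
\item $\gamma=e^{-\xi^2}$ on $\Xi_-$ and $\gamma=0$ on $\Xi_+$. Since
$H_-'>0$, we have $\ip{H'}\gamma>0$.
\end{itemize}
In this section $\omega=e^{\pm\kappa\xi_*}$, with $\kappa>0$ small. Define
Hilbert spaces by
\[
\|v\|_\V^2=\int\omega(\rho^6v'''^2+\chi v^2),\qquad
\|g\|_\G^2=\int\omega^{-1}(\rho^6g'^2+\rho^4g^2).
\]
If the first norm is finite, then $v$ is a quadratic polynomial plus
$O(|\xi|^{-1/2})$ at each drop end. For membership in $\V$ we require both
polynomials to be \emph{the same affine function} $c_0+c_1\xi$. This condition
couples the two edges. Test functions are dense in $\G$, and $\V\subset\G^*$.
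The linearized operator $L:\V\to\G^*$ is
\[
Lv=v'-\big(H^3v'''+3Vv+\ip v\gamma HV\big)' .
\]
The rank one term comes from letting the speed depend on $v$. We also set
\[
\RR v=-(\omega v')'+M\omega\chi v .
\]

\begin{lemma}\label{gard}
Take $M$ large and then $\kappa$ small.

(a) $\RR:\V\to\G$ is an isomorphism. The form $\ip v{\RR\tilde v}$ is an inner
product on $\V$, and its norm dominates the $L^2$ norm on each compact set.

(b) For some $c,C,R>0$ we have
$\ip{Lv}{\RR v}\le-c\|v\|_\V^2+C\int_{|\xi|\le R}v^2$.
\end{lemma}

\begin{proof}
(a) $\RR$ is bounded by Hardy's inequality. When we integrate by parts, the
terms at the two drop ends cancel. So the form is symmetric, and
\[
\ip v{\RR v}=\int_{\rm drop}(v'-c_1)^2+\int_{\rm film}\omega v'^2
+M\int\omega\chi v^2+2c_1(v_+(0)-v_-(0)).
\]
The last term is absorbed for large $M$, uniformly in $\kappa\le1$, because
\begin{equation}\label{trace}
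c_1^2\le C\int_{\rm drop}(v'-c_1)^2+C\int_{|\xi|\le1}v^2,\qquad
v_\pm(0)^2\le CM^{-1/2}\int_{0\le\pm\xi\le1}(v'^2+Mv^2).
\end{equation}
In particular $\RR$ is injective. Given $g\in\G$, the equation $\RR v=g$ has a
one-parameter family of solutions of finite norm on each line. Each is
asymptotically affine at the drop end. Matching imposes two linear conditions
on the two parameters, so injectivity implies surjectivity.

(b) Integration by parts gives
\begin{align*}
\ip{v'}{\RR v}&=-\tfrac12\int\big(\omega'v'^2+M(\omega\chi)'v^2\big),\\
\ip{H^3v'''}{(\RR v)'}&=-\int H^3v'''(\omega v')''
-M\int v''\big(H^3(\omega\chi v)'\big)' .
\end{align*}
The principal part of the second line is
$-\int\omega H^3(v'''^2+M\chi v''^2)$. For $\pm\xi\ge1$ we have
\begin{equation}\label{wt}
0\le\omega'\le2\kappa\omega,\qquad|\omega''|\le\omega' .
\end{equation}
In that region, the terms of the second line in which $\omega$ is
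differentiated are at most
$CM\int\omega'(|v|+|v'|+|v''|)(|v''|+|v'''|)$. This is a fraction
$O(\sqrt\kappa)$ of the negative terms already found.

Every other term of $\ip{Lv}{\RR v}$ is \emph{localized}. By this we mean that
for each $\epsilon>0$ it is at most $\epsilon\|v\|_\V^2+C\int_{|\xi|\le R}v^2$
for suitable $C$ and $R$. Indeed, on compact sets these terms are of lower
order. At the film ends they contain one of the exponentially small factors
$H'$ and $V$. At the drop ends they are bounded by
$C\|v\|_\V\int\rho^2|v'''|$, whose tail is $O(R^{-1/2})\|v\|_\V^2$.
\end{proof}

\begin{proposition}\label{spec}
There are an integer $N\ge0$, a real $N\times N$ matrix $\bN$ with spectrum in
$\{\Re\lambda\ge0\}\setminus\{0\}$, numbers $\Lambda\ge|\bN|+1$ and $c_2>0$,
and vector functions $\bg\in\G^N$ and $\be$ with the following properties.

(a) $\ip{Lv}\bg=\bN\ip v\bg$ for all $v\in\V$. On each line, the entries of
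$\be$ are polynomials times $e^{-\xi^2}$. The matrix $(\ip{e_i'}{g_j})$ is the
identity.

(b) If $v_\tau=Lv-\Lambda\be'\cdot\ip v\bg$ in distributions for $\tau<0$, and
$\int_{-\infty}^0e^{c_2\tau}\|v\|_\V^2\,d\tau<\infty$, then $v=0$.

(c) $\bg$ is holomorphic on $\Sigma$ (narrowed if necessary). It decays
exponentially at the film ends and is $O(|\xi|^{-3})$ at the drop ends. The
function $\Gamma=H^3\bg'$ satisfies
\begin{equation}\label{adj}
-\Gamma'''+(3V-1)\bg'+\ip{HV}{\bg'}\gamma=\bN\bg .
\end{equation}
Moreover $\Gamma=\frac12\Gamma_2\xi^2+\Gamma_1\xi+O(\log|\xi|)$ at both drop
ends, with the same constants $\Gamma_1,\Gamma_2$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the completion of $\V$ in the inner product of
Lemma~\ref{gard}. Then $\V\subset\mathcal H\subset\G^*$ is a Gelfand triple,
and $-L$ is coercive up to a compact term of lower order. So $L$ generates an
analytic semigroup. Its spectrum in some half plane $\Re\lambda>-c$ consists
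of finitely many eigenvalues of finite multiplicity. If $Lv=0$, then
Lemma~\ref{nondeg} gives $v=c_1H'$ and $\ip v\gamma=0$, so $v=0$.

Let $\ip\cdot\bg$ be real coordinates for the spectral projection belonging to
$\Re\lambda\ge0$, and let $\bN$ be the matrix of $L$ in these coordinates. The
$g_j'$ are linearly independent and grow at most exponentially. So $\be$
exists by completeness of the Hermite functions. This proves (a).

The operator $L-\Lambda\be'\cdot\ip\cdot\bg$ also satisfies
Lemma~\ref{gard}(b). Suppose it has an eigenfunction $v$ with
$\Re\lambda\ge0$. Then $(\bN-\Lambda-\lambda)\ip v\bg=0$, so $\ip v\bg=0$.
Hence $Lv=\lambda v$ and $v$ has zero spectral projection, which is
impossible. So its semigroup decays exponentially in $\mathcal H$. A function
$v$ as in (b) is a variational solution, and (b) follows if $c_2$ is below the
decay rate.

Equation (\ref{adj}) is (a) for compactly supported $v$. At the film end of
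$\Xi_-$, membership in $\G$ already gives exponential decay. At the film end
of $\Xi_+$ the coefficients of (\ref{adj}) converge exponentially. The
limiting system has modes $e^{-\mu\xi}$, where $\mu-h_+^3\mu^4$ is an
eigenvalue of $\bN$. No such $\mu$ has $-\kappa/2\le\Re\mu<0$, since
$\Re(\mu-h_+^3\mu^4)\le\Re\mu+8h_+^3(\Re\mu)^4<0$ there. None is imaginary,
since $0$ is not an eigenvalue. So all modes allowed by $\G$ decay
exponentially.

At a drop end, (\ref{adj}) shows that $\Gamma'''$ is integrable. Hence
$\Gamma=O(\xi^2)$, $\bg=O(|\xi|^{-3})$ and $\Gamma'''=O(|\xi|^{-3})$, which
gives the expansion. Now use (a) with $v=c_0+c_1\xi$ near both drop ends.
Integration by parts leaves a term $\Gamma_2c_0-\Gamma_1c_1$ from each end,
with opposite signs. So the constants agree. The bounds extend to $\Sigma$ by
Gronwall's inequality on vertical segments. At the drop ends one uses the
unknowns $(\xi^3\bg,\xi^{-2}\Gamma,\xi^{-1}\Gamma',\Gamma'')$, whose system
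has coefficients $O(1/|\xi|)$.
\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cor}}\label{pf2}

\subsection{Coordinates and norms}
We use the position $a$ of the droplet as the time variable, and put
$y=x-a\in\T_X=D\cup I$. The derivative $\partial_a$ is always taken at fixed
$y$. Set
\[
\beta=\frac{\log(1/\theta)}{2\ell},\quad\e=\frac1{32(N+1)},\quad
d(a)=d_0e^{-\beta a},\quad\eta(a)=\eta_0e^{-\e\beta a},\quad[k]=k!^{1+\e}.
\]
The small number $\eta_0$ is chosen after all other constants, and then $d_0$
is taken much smaller. Constants $C,c$ are independent of $\eta_0$, $d_0$ and
$k$ unless we say otherwise. A term $o(1)$ tends to zero uniformly as
$d_0\to0$.

The edge width $\delta(a)=(1+o(1))d(a)$ will be defined in \S\ref{approx}. Let
$\tilde y$ be the signed distance from the nearer of the edges $y=0$ (sign
$+$) and $y=\ell$ (sign $-$). The variable $\xi=\tilde y/\delta$ identifies
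$\T_X$ with part of $\Xi$, and so defines $\rho,\chi,\xi_*$ on $\T_X$.
\emph{From now on a prime means $\delta\partial_y$. Spatial integrals and
pairings use $d\xi=dy/\delta$ unless $dy$ is written.} The fast time is given
by $d\tau=da/\delta$.

Fix a cutoff $\chi_0(\tilde y)$ that equals $1$ near $0$ and is supported in
$|\tilde y|<\ell_0=\min(1,\ell/10)$. For a function $g$ on $\Xi$ put
$g^\sharp=\chi_0g(\xi)$.

For a perturbation $u$ of the height we always write
\[
v=\delta^{-2}u,\qquad w=v''+\delta^2v,\qquad v_k=\delta^{-2}\partial_a^ku .
\]
At a fixed time put $|v|_J^2=\int_Jv^2\,dy$ and
\[
\|v\|_D^2=\int_D\rho^6w'^2+\int_{|\xi|\le1}v^2,\qquad
\|v\|^2=\|v\|_D^2+\int_I(w'^2+v''^2+\delta v^2).
\]
Let $\varpi=1$ on $D$ and $\varpi=\min\{(1+|\xi|)^2,\delta^{-1/2}\}$ on $I$. A
forcing term is given in the form $f=f_0+f_1'+f_2''$, with $f_2$ supported in
$I$, and is measured by
\[
\|f\|_*^2=\int\big(\varpi^2\rho^{-2}f_0^2+\varpi\rho^{-6}f_1^2+f_2^2+f_2'^2\big).
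\]

\begin{lemma}\label{struct}
Let $v\in H^3(\T_X)$ have mean zero. There is a function
$T=\alpha_0+\alpha_1\delta^{-1}\sin y+\alpha_2(1-\cos y)$, with
$|\alpha_0|+|\alpha_1|\le C\|v\|_D$ and $|\alpha_2|\le C\|v\|$, such that
\[
|(v-T)^{(i)}|\le C\rho^{-1/2-i}\|v\|_D\quad\text{on }D,\qquad i=0,1,2 .
\]
Consequently, on $D$,
\[
|v|\le C\rho(\|v\|_D+\delta\|v\|),\qquad|v'|\le C\|v\|,\qquad
|w|\le C(\rho^{-5/2}+\delta^2)\|v\| .
\]
Also $\int_I(\varpi^{-2}v^2+\varpi^{-1}v'^2+v'''^2)\le C\|v\|^2$.
\end{lemma}

\begin{proof}
Let $T$ agree with $v$ to second order at $y=-\pi$. Then $v-T$ is the integral
of $w'$ from that point against the kernel
$\delta^{-2}(1-\cos\delta(\xi-\xi_1))$. The Cauchy--Schwarz inequality gives
the bounds on $v-T$. Restricting to $|\xi|\le1$ bounds $\alpha_0$ and
$\alpha_1$. The identity $\int_Dv\,dy=-\int_Iv\,dy$ then bounds $\alpha_2$.
The last claim follows from Hardy's inequality and from
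$\delta^{1/2}\int_Iv'^2\le C\int_I(v''^2+\delta v^2)$.
\end{proof}

For functions of time put
$\tn q_{k,\nu}^2=\int_0^\infty\eta^{2k}d^{-2\nu-1}|q|^2\,da$. Define
\begin{gather*}
\|u\|_\XX=\sum_{k\ge0}\frac1{[k]}
\Big(\sup_{y,a}\eta^kd^{-3/8}\frac{|v_k|}\rho+\tn{\|v_k\|}_{k,3/8}\Big),\\
\|f\|_{\YY_\nu}=\sum_{k\ge0}\frac1{[k]}
\tn{\|\partial_a^kf_0+(\partial_a^kf_1)'\|_*}_{k,\nu},\qquad
\|z\|_{\ZZ_\nu}=\sum_{k\ge0}\frac1{[k]}\tn{\partial_a^kz}_{k,\nu}.
\end{gather*}
Elements of $\XX$ and $\YY_\nu$ are smooth in $a\in\R$, vanish for $a\le0$ and
have mean zero in $y$. Those of $\YY_\nu$ are pairs $(f_0,f_1)$, with $f_2=0$.
Elements of $\ZZ_\nu$ are functions of $a\ge0$ alone. Lowering the index by
$\nu'$ gains a factor $d_0^{\nu'}$ in these norms. Using $d$ in place of
$\delta$ throughout gives a uniformly equivalent norm on $\XX$. Let
$\mathcal K$ be the closed unit ball for that norm. It does not depend on
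$\delta$.

For a positive weight $W(y,a)$, we write $q=\OO(W)$ if
\[
\sum_{k\ge0}\frac1{[k]}\sup_{y,\,a\ge0}\frac{\eta^k|\partial_a^{k+i}q|}W\le C,
\qquad i=0,1,2 .
\]
Since $\binom kj[j][k-j]\le[k]$, Leibniz's rule shows that such bounds
multiply, and that such functions act as multipliers in our norms. For $i=0$
the terms with $k\ge1$ add up to at most $C\eta_0$. So \emph{commutators with
time derivatives gain a factor $\eta_0$}.

\subsection{The approximate solution}\label{approx}
In the moving frame the film travels from $y=\ell$ to $y=0$. It passes in turn
through
\[
I_2=[0.8\ell,0.9\ell],\qquad I_1=[0.6\ell,0.7\ell],\qquad I_0=[0.4\ell,0.6\ell].
\]
Fix smooth functions $\zeta_2,\zeta_1,\zeta_D$ of $y$, supported in $I_2$,
$I_1$ and $[-4,-2]$ respectively, each with $\int\zeta\,dy=1$. Put
\[
m_u(x)=\int\zeta_2(y)\,u(y,x-y)\,dy,\qquad
\mathcal Mu=\zeta_1(y)m_u(a+y)-\zeta_D(y)\int\zeta_1(y_1)m_u(a+y_1)\,dy_1 .
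\]
Thus $m_u(x)$ is the excess thickness at the point $x$, measured while that
point crosses $I_2$. We transfer this excess to the approximate solution while
the point crosses $I_1$.

Fix $\hat u\in\mathcal K$ and write $\hat m=m_{\hat u}$. All estimates below
are uniform in $\hat u$. Define
\begin{gather*}
\Phi(x)=h_+d(x)^2+\sum_{j\ge0}\theta^j\hat m(x-j\ell),\qquad
\delta(a)=(\Phi(a)/h_+)^{1/2},\\
F(y,a)=\Phi(a+y)-\hat m(a+y)\int_0^y\zeta_1\,dy,\qquad-\ell_0\le y\le\ell+\ell_0 .
\end{gather*}
Since $\Phi(x)-\hat m(x)=\theta\Phi(x-\ell)$, we have
$F=\theta\Phi(a+y-\ell)$ for $y\ge0.7\ell$. Also
\begin{equation}\label{F}
F(0,a)=h_+\delta^2,\qquad F(\ell,a)=h_-\delta^2,\qquad
F_a-F_y=\zeta_1\hat m(a+y).
\end{equation}
The function $F(\cdot,a)$ involves $\hat m(x)$ only for $x\le a+0.7\ell$, and
hence $\hat u$ only at times before $a-0.1\ell$. For such $x$ and for $i\le5$,
\[
\eta(a)^k|\hat m^{(k+i)}(x)|\le
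C[k+i]\,e^{-\e\beta\ell k/10}\,d(x)^{2+3/8}\eta(x)^{-5}.
\]
The exponential factor pays for the $i$ extra derivatives. We have
$\theta^jd(x-j\ell)^2=d(x)^2$, and $\hat m(x)=0$ for $x\le0$. Summing over $j$
shows that $F-h_+d(a+y)^2$ and its derivatives of order at most three are
$\OO(d_0^{1/4}d^2)$. In particular
\[
\delta=(1+o(1))d,\qquad\delta_a/\delta=-\beta+o(1),\qquad\delta,\delta_a=\OO(d).
\]
We shall use the following rule without comment. If $\Psi(y,z)$ is holomorphic
and bounded by $W(y,a)$ for $|z-\delta(a)|<c\delta(a)$, then
$\Psi(y,\delta(a))=\OO(W)$. To see this, expand in powers of $z-\delta(a)$ and
use the gain of $\eta_0$ noted above.

Now put
\[
G=\delta^2\cos^2\frac{\tilde y}2\;H_\pm\Big(\frac2\delta\tan\frac{\tilde y}2\Big),
\qquad G_\infty=\delta^2h_\pm\cos^2\frac{\tilde y}2,\qquad
\phi=\frac1{1+e^{\mp\xi}} .
\]
At both parabolic ends $H_\pm=\frac12\xi^2+b-\frac2{3\xi}+O(\xi^{-2})$. So $G$
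is $C^3$ across the center $y=-\pi$, and $G=Q+\OO(\delta^2)$ on $D$. For any
function $P$,
\[
(\partial_y^3+\partial_y)\big[\cos^2\tfrac y2\,P(2\tan\tfrac y2)\big]
=\cos^{-4}\tfrac y2\;(\partial^3P)(2\tan\tfrac y2),
\]
because the two sides have the same leading coefficient and both vanish for
quadratic $P$. With $J(h)=h^3(h_{yyy}+h_y)$, this gives the exact identity
\begin{equation}\label{mob}
J(G)=\delta^3(G-G_\infty).
\end{equation}
The approximate solution is
\[
\bar h=A(a)\cdot\begin{cases}
G+\chi_0\phi(F-G_\infty)&\text{on }D,\\
F+\chi_0\big[G-G_\infty-(1-\phi)(F-G_\infty)\big]&\text{on }I.
\end{cases}
\]
The two formulas agree where $\chi_0=1$. The factor $A$ is chosen so that
$\int\bar h\,dy=2\pi$. Thus $A-1$ and $A_a$ are $\OO(\delta^2)$. Put
$\bar H=\delta^{-2}\bar h$ and $\bar V=\bar H^2(\bar H'''+\delta^2\bar H')$.
Let $\ee=1$ on $D$ and $\ee=e^{-c|\xi|}$ on $I$. Here $c$ depends only on
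$H_\pm$, and we may assume $\kappa<c$.

\begin{lemma}\label{app}
(a) $\bar H\asymp\rho^2$, $\bar H=\OO(\rho^2)$, $1/\bar H=\OO(\rho^{-2})$ and
$\bar V=\OO(\ee+\delta^3)$. On $I$ we have $\bar H'=\OO(\ee+\delta)$.

(b) On the support of $\chi_0$, both $\bar H/H-1$ and $\bar V-V$ are
$\OO(\delta(1+|\xi|))$.

(c) $\bar h_a-\bar h_y+\delta^{-3}J(\bar h)_y=\mathcal M\hat u+\delta r$, where
$r=r_0+r_1'$ has mean zero, $r_0=\OO(\delta\ee+\delta^3)$ and
$r_1=\OO(\delta\rho\ee+\delta^3)$.
\end{lemma}

\begin{proof}
By (\ref{F}), $\delta^{-2}(F-G_\infty)=\OO(\delta(1+|\xi|))$ near the edges,
and its first three $\xi$-derivatives are $\OO(\delta)$. So, up to errors
that are $\OO(\delta e^{-c|\xi|})$ together with three $\xi$-derivatives,
$\bar H/A$ equals $\delta^{-2}G$ on $D$ and $\delta^{-2}F+(H-h_\pm)^\sharp$ on
$I$. The $i$th $\xi$-derivative of $\delta^{-2}F$ is $\OO(\delta^i)$. With
(\ref{mob}), this gives (a) and (b).

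Let $B=G_\infty$ on $D$ and $B=F$ on $I$. This function is continuous. Take
\[
r_1=\bar H\bar V-\bar H+\delta^{-2}AB,\qquad
r_0=\delta^{-1}(\bar h_a-AB_y-\mathcal M\hat u).
\]
On $D$, (\ref{mob}) gives
$r_1=(A^4-A)\delta^{-2}(G-G_\infty)+\OO(\delta)=\OO(\delta\rho)$, and each
term of $r_0$ is $\OO(\delta)$. On $I$, (\ref{ode}) gives
$r_1=\delta^{-5}J(AF)+\OO(\delta\ee)$, and (\ref{F}) gives
$\delta r_0=(\bar h-AF)_a+A_aF+(A-1)\zeta_1\hat m$. The stated bounds follow.
\end{proof}

We shall find $h=\bar h+u$ solving
\begin{equation}\label{frame}
h_a-h_y+\delta^{-3}(1+\mu)J(h)_y=0,\qquad\mu=\ip v{\gamma^\sharp}.
\end{equation}
This is (\ref{evolve}) when $dt/da=\delta^{-3}(1+\mu)$. Define
\begin{align*}
j(v)&=\bar H^3w'+3\bar Vv+\mu\bar H\bar V,\\
n(v)&=(1+\mu)(1+v/\bar H)^3(\bar H\bar V+\bar H^3w')-\bar H\bar V-j(v),\\
\PP_0u&=\delta^{-1}(u_a+\mathcal Mu)-v'+j(v)' .
\end{align*}
If $u=\hat u$, then (\ref{frame}) is equivalent to
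\begin{equation}\label{fix}
\PP_0u=-r-n(v)' .
\end{equation}
We first study the stabilized operator
$\PP u=\PP_0u+\Lambda(\be^\sharp)'\cdot\ip v{\bg^\sharp}$.

\subsection{An energy estimate}

\begin{proposition}\label{energy}
Let $u$ be smooth in $a$ with values in $H^3(\T_X)$. Suppose that $u$ has mean
zero, vanishes for $a\le0$, and satisfies $\PP u=f=f_0+f_1'+f_2''$. Then for
every $k\ge0$,
\[
\sup\eta^kd^{-3/8}\frac{|v|}\rho+\tn{\|v\|}+\sqrt k\,\tn{|v|_I}
\le C\tn{\|f\|_*}+C\tn{|v|_{I_0}} .
\]
Here $\tn\cdot=\tn\cdot_{k,3/8}$, and time may be restricted to any interval
$[0,a_1]$.
\end{proposition}

\begin{proof}
\emph{Step 1: the functional.} Let $K$ and $\Omega$ be large constants, to be
chosen in this order. Outside $I_0$ define
\[
\omega=\Big(\frac{(1+\Omega^{-1})e^{K\delta\xi_*}}{e^{-\kappa\xi_*}+\Omega^{-1}}\Big)^{\pm1}.
\]
On $I_0$, join the two expressions by a fixed partition of unity in $y$. Then
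$\omega=1$ on $D$, and $|\omega'|+|\omega''|\le C\delta$ on $I_0$. On
$I\setminus I_0$, for $|\xi|\ge1$, we have (\ref{wt}) and
\[
\omega'=(\kappa p_\Omega+K\delta)\omega,\qquad
p_\Omega=(1+e^{\kappa|\xi|}/\Omega)^{-1}\ge\tfrac12e^{-\kappa|\xi|}.
\]
Put $\RR_av=-(\omega v')'+\omega(M\chi-\delta^2)v$ and $E=\ip v{\RR_av}$, and let
\[
\DD=\|v\|_D^2+\int_I\omega\big[v'''^2+v''^2+(p_\Omega+\delta)(v'^2+v^2)\big].
\]
By Lemma~\ref{struct}, $\DD\asymp\|v\|^2$, with constants depending on $K$ and
$\Omega$. We claim that
\begin{equation}\label{coer}
\sup v^2/\rho^2+\int_Iv^2\le CE .
\end{equation}
On $D$ write $v=\alpha\delta^{-1}\sin y+\tilde v$, with
$\int_D\tilde v\sin y=0$. Then
\[
\int_D(v'^2-\delta^2v^2)=\int_D(\tilde v'^2-\delta^2\tilde v^2)
+2\alpha\big(v|_{y=0}-v|_{y=\ell}\big).
\]
By Wirtinger's inequality, $\int_D(\tilde v_y^2-\tilde v^2)\,dy$ is coercive
on those $\tilde v\perp\sin y$ that have zero mean and zero boundary values.
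For general $\tilde v$, the integral on the right is therefore at least
\[
c\int_D\tilde v'^2-C\delta\big(v^2|_{y=0}+v^2|_{y=\ell}+|v|_I^2\big),
\]
where we used $\int_Dv=-\int_Iv$. The argument of (\ref{trace}) now gives
$E\ge c\big(\alpha^2+\int_D\tilde v'^2+\int_I(v'^2+v^2)\big)$, provided $M$
exceeds an absolute constant. This implies (\ref{coer}).

\emph{Step 2: a differential inequality.} We claim that
\begin{multline}\label{di}
E_\tau+c\DD+\Big(\frac K2-C_0\Big)\delta\int_{I\setminus I_0}\omega(v'^2+v^2)\\
\le C_1\int_{|\xi|\le R}v^2+C_0\delta^{-4}\int_{I_1}\omega\,m_u(a+y)^2\,dy
+C\|f\|_*^2+C|v|_{I_0}^2 .
\end{multline}
Here $C_0$ is independent of $K$ and $\Omega$, while $c$, $C_1$ and $R$ are
independent of $\Omega$.

Lemma~\ref{struct} and integration by parts give
$|\int_D(v'^2-\delta^2v^2)|\le C\|v\|^2$. Hence $\delta E$ is at most
\begin{equation}\label{low}
C_0\delta\int_I\omega(v'^2+v^2)+o(1)\DD .
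\end{equation}
The same bound holds for the terms of $E_\tau$ that come from the time
dependence of $\delta$, $\chi$ and $\omega$, because
$|\omega_\tau|\le C\delta(1+|\xi|)p_\Omega\omega=o(1)(p_\Omega+\delta)\omega$.
The rest of $E_\tau$ is $2\ip{\delta^{-1}u_a}{\RR_av}$. We substitute the
equation and sort the terms.

(i) The terms $v'$ and $(\bar H^3w')'$ are treated as in Lemma~\ref{gard}(b),
using (\ref{wt}) and the identity $\RR_av=-w$ on $D\cap\{|\xi|\ge2\}$. They
supply the positive terms on the left of (\ref{di}). On $I_0$ they leave an
error $C|v|_{I_0}^2+o(1)\DD$.

(ii) On $I$ and on $\{|\xi|\le2\}$ there are new terms. They come from the
$\delta^2$ in $w$ and $\RR_a$, from the part $\delta$ of the bound on
$\bar H'$, and from the part $\delta^3$ of the bound on $\bar V$. All are
$o(1)\DD$. For example, $\delta\int_I|v'v''|\le C\delta^{3/4}\|v\|^2$.

(iii) The other terms from $j(v)$, and the feedback term, are localized, with
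$\DD$ in place of $\|v\|_\V^2$. This holds uniformly in $\Omega$ once $d_0$ is
small. Indeed $\ee/p_\Omega\to0$ uniformly as $|\xi|\to\infty$ in the film.
Also $\DD$ uniformly controls $\sup_Dv^2/\rho^2$, the integral
$\int e^{-\kappa|\xi|}v^2$ over the film behind the droplet, and, by Hardy's
inequality, $\int(1+\xi)^{-4}v^2$ over the film ahead. In particular, the part
of $\ip v{\bg^\sharp}$ or $\ip v{\gamma^\sharp}$ that comes from $|\xi|>R$ is
at most $\epsilon(R)\DD^{1/2}$, where $\epsilon(R)\to0$ independently of
$\Omega$.

(iv) We have $|\ip f{\RR_av}|\le C\|f\|_*\|v\|$. For $f_0$ and $f_1$ this
follows from Lemma~\ref{struct}. For $f_2$, integrate by parts once against
$(\omega v')'$ and twice against the remaining term.

(v) The term $\mathcal Mu$ contributes at most
$C_0\int_{I_1}\omega(\delta^{-4}m_u^2+v^2)\,dy+o(1)\DD$. Its part in $D$ is
negligible, since $|w|\le C\delta^2\|v\|$ on the support of $\zeta_D$.

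This proves (\ref{di}). The integral $m_u(a+y)$ samples $u$ on $I_2$ at times
in $[a-\ell,a]$. The values of $\omega$ on $I_1$ are at most twice its values
on $I_2$. So after integration against $d^{-3/4}d\tau$, the $m_u$ term is
bounded by the integral of $\delta\int_{I_2}\omega v^2$, with a constant
independent of $K$ and $\Omega$. We fix $K$ large enough to absorb both this
term and the term of type (\ref{low}) produced by the weight $d^{-3/4}$.

\emph{Step 3: the local term.} Let $\epsilon>0$. We claim that for some
$\Omega$, all small $d_0$ and all $\tau$,
\begin{equation}\label{loc}
\int_{\tau-1}^\tau\int_{|\xi|\le R}v^2\le
\int_0^\Omega e^{-c_2s}\big(\epsilon\DD+\Omega\|f\|_*^2\big)(\tau-s)\,ds .
\end{equation}
If not, there are counterexamples with $\Omega\to\infty$ and with $d_0\to0$ as
fast as we like. Shift time so that $\tau=0$, and normalize the left side to
be $1$. In the variables $(\xi,\tau)$ we have
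$\delta^{-1}u_a=v_\tau+\delta_a(2v-\xi v')$. Locally, $v$ is bounded in
$L^2H^3$, $v_\tau$ is bounded in $L^2H^{-1}$, and $f\to0$. By the Aubin--Lions
lemma, a subsequence converges in $L^2_{\rm loc}$ to a nonzero function $v$ on
$\Xi\times(-\infty,0]$.

The term $\mathcal Mu$ vanishes near the edges. By Lemma~\ref{app}(b) and the
tail bound in (iii), the limit solves $v_\tau=Lv-\Lambda\be'\cdot\ip v\bg$.
Taking weak limits of $\alpha_0$ and $\alpha_1$ in Lemma~\ref{struct} shows
that $v$ has the same affine asymptote at both drop ends. Since
$\omega\to e^{\pm\kappa\xi_*}$ and $p_\Omega\to1$ locally, we get
$\int_{-\infty}^0e^{c_2\tau}\|v\|_\V^2\,d\tau<\infty$. This contradicts
Proposition~\ref{spec}(b).

\emph{Step 4: integration.} Integrate (\ref{di}) against $d^{-3/4}d\tau$. Sum
(\ref{loc}) over unit intervals with the same weight, which is nearly constant
on intervals of length $\Omega$. For small $\epsilon$ the local term is
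absorbed. So for every $a_*\ge0$,
\[
(d^{-3/4}E)(a_*)+\int_{a\le a_*}d^{-3/4}\|v\|^2\,d\tau\le
C\int_{a\le a_*}d^{-3/4}\big(\|f\|_*^2+|v|_{I_0}^2\big)\,d\tau .
\]
Integrate this inequality over $a_*\in[0,a_1]$ against
$-\partial_a\eta^{2k}=2k\e\beta\eta^{2k}$, and add $\eta(a_1)^{2k}$ times the
case $a_*=a_1$. With (\ref{coer}), this proves the proposition.
\end{proof}

\subsection{The stabilized linear problem}

\begin{proposition}\label{stab}
For $f\in\YY_{3/8}$, the equation $\PP u=f$ has a unique solution $u\in\XX$.
It satisfies $\|u\|_\XX\le C\|f\|_{\YY_{3/8}}$.
\end{proposition}

\begin{proof}
On bounded time intervals the equation is uniformly parabolic, with finite
rank terms and a term delayed by at least $\ell/10$. So it has a unique
solution that vanishes for $a\le0$. This solution has mean zero and is smooth
in $a$ with values in $H^3$. We estimate its norm truncated to $a\le a_1$ and
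$k\le k_1$, and then let $a_1,k_1\to\infty$.

Apply $\partial_a^k$ to $\delta\PP u=\delta f$. The part
$\partial_a-\partial_y+\mathcal M$ commutes with $\partial_a$. The remaining
terms are bounded from $\|\cdot\|$ to $\|\cdot\|_*$, with coefficients
controlled by Lemma~\ref{app}(a). Only $(\bar H^3w')'$ needs comment. Let
$\chi_1$ be a cutoff supported in $I$ and equal to $1$ there for $|\xi|\ge1$.
We write this term as $f_1'+f_2''$, with
\[
f_2=\chi_1\bar H^3w,\qquad f_1=(1-\chi_1)\bar H^3w'-(\chi_1\bar H^3)'w,
\]
and likewise when $\bar H^3$ is replaced by one of its time derivatives. After
summation over $k$, the commutators thus contribute at most
$C\eta_0\|u\|_\XX$.

Apply Proposition~\ref{energy} to $\partial_a^ku$. There is a constant $k_0$
such that for $k>k_0$ the term $|v_k|_{I_0}$ is absorbed on the left.

For $k\le k_0$ we use the design of $\mathcal M$. On $[0.4\ell,0.9\ell]$ put
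$q=\delta^2(j(v)-f_1)$. There the equation reads
\[
(\partial_a-\partial_y)(u-q)=S-\zeta_1(y)m_u(a+y),\qquad S=\delta f_0-q_a .
\]
Integrate along the line $a+y=x$ from $y_2\in I_2$ to $y\in I_0$, and average
over $y_2$ with weight $\zeta_2$. The two occurrences of $m_u(x)$ cancel,
leaving
\[
u(y,x-y)=q(y,x-y)+\int\zeta_2(y_2)\Big[-q(y_2,x-y_2)
+\int_y^{y_2}S(y_1,x-y_1)\,dy_1\Big]dy_2 .
\]
The right side involves no later times, and the formula commutes with
$\partial_a$. On $J=[0.4\ell,0.9\ell]$ we have $\varpi=\delta^{-1/2}$.
Therefore
\[
|\delta^{-1}f_0|_J\le\|f\|_*,\qquad
|\delta^{-2}q|_J\le C\delta^{1/2}(\|v\|+\|f\|_*),
\]
with corresponding bounds for time derivatives. Hence
\[
\sum_{k\le k_0}\tn{|v_k|_{I_0}}_{k,3/8}\le
C\|f\|_{\YY_{3/8}}+C\sup_a\frac{d^{1/2}}\eta\,\big(\|u\|_\XX+\|f\|_{\YY_{3/8}}\big).
\]
Only derivatives of order at most $k_0+1$ are used on the right. Altogether
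$\|u\|_\XX\le C\|f\|_{\YY_{3/8}}+(C\eta_0+o(1))\|u\|_\XX$, which proves the
estimate.
\end{proof}

\subsection{Removing the stabilization}
The next lemma is the reason for using Gevrey norms. An imaginary eigenvalue
costs only a small power of $d$.

\begin{lemma}\label{center}
Let $\lambda$ be an eigenvalue of $\bN$ and let $0\le\nu\le1$. For
$q\in\ZZ_{\nu+2\e}$ the equation $\delta z_a=\lambda z+q$ has a unique
solution $z\in\ZZ_\nu$, and
$\|z\|_{\ZZ_\nu}\le C\eta_0^{-1}\|q\|_{\ZZ_{\nu+2\e}}$.
\end{lemma}

\begin{proof}
Solutions of the homogeneous equation have nondecreasing modulus. This gives
uniqueness. Fix a cutoff $\vartheta(a)$ of Gevrey order less than $1+\e$, with
$\vartheta=0$ for $a\le0$ and $\vartheta=1$ for $a\ge1$. Its translates are
uniformly $\OO(1)$. By approximation, we may assume that $q$ vanishes for
large $a$. We take the solution $z$ that also vanishes for large $a$.

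Write $z_k=\partial_a^kz$, $q_k=\partial_a^kq$ and
$Z_k=\tn{z_k}_{k,\nu}/[k]$. Then
\begin{equation}\label{zk}
\delta z_{k+1}+(k\delta_a-\lambda)z_k=q_k-R_k,\qquad
R_k=\sum_{i=2}^k\binom ki(\partial_a^i\delta)z_{k+1-i}.
\end{equation}
Put $\mathsf R_k=\tn{R_k/(k\delta)}_{k,\nu}/[k]$, with $\mathsf R_0=0$. Since
$\binom ki\le k\binom k{i-1}$, we have
$\sum_{k\le k_1}\mathsf R_k\le C\eta_0\sum_{k\le k_1}Z_k$. For a small
constant $c_3$, define $a_k$ by $(k+1)^{1+\e}d(a_k)/\eta(a_k)=c_3$.

For $a\ge a_k$ we have $k\delta\le c_3$, and we solve (\ref{zk}) for
$\lambda z_k$, using $\lambda\ne0$. The contribution of this range to $Z_k$ is
at most
\[
Cc_3(Z_k+Z_{k+1})+C\mathsf R_k+C\tn{q_k}_{k,\nu}/[k].
\]
For all large $k$ this contribution is zero, because $z$ has bounded support.

The range $0\le a\le a_k$ is empty unless $1/k=o(1)$. Let $\varphi$ be a
cutoff that passes from $1$ to $0$ on $[a_k,a_k+1]$, with bounded derivative.
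By (\ref{zk}), $Y=\varphi\eta^kd^{-\nu-1/2}z_k$ satisfies
\[
Y_a=\lambda_kY+\eta^kd^{-\nu-1/2}\big(\varphi_az_k+\varphi(q_k-R_k)/\delta\big),
\]
where $\Re\lambda_k\ge-k\delta_a/\delta-k\e\beta\ge\beta k/2$. Integrate
backwards from $a_k+1$. For $a\le a_k+1$ we have
$k\delta\ge c\eta d^\e\ge c\eta_0d^{2\e}$. So this range contributes at most
\[
CZ_k/k+C\mathsf R_k+C\eta_0^{-1}\tn{q_k}_{k,\nu+2\e}/[k].
\]
Sum both contributions over $k\le k_1$, with $k_1$ large, and absorb the terms
containing $Z_k$ and $\mathsf R_k$.
\end{proof}

\begin{lemma}\label{proj}
For $u\in\XX$,
\[
\big\|\delta\partial_a\ip v{\bg^\sharp}-\bN\ip v{\bg^\sharp}
-\ip{\PP_0u}{\bg^\sharp}\big\|_{\ZZ_{7/8}}\le C\|u\|_\XX .
\]
\end{lemma}

\begin{proof}
In this proof we decrease the exponent in $\ee$ to suit the decay of $\bg$.
The supports of $\mathcal Mu$ and $\bg^\sharp$ are disjoint. Hence
\[
\delta\partial_a\ip v{\bg^\sharp}=\ip{\PP_0u}{\bg^\sharp}
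+\ip{j(v)-v}{(\bg^\sharp)'}+\ip v{\OO(\delta\rho^{-3}\ee)} .
\]
Let $\tilde\Gamma=\Gamma^\sharp$ on $I$, and on $D$ let
\[
\tilde\Gamma=\Gamma_2\frac{1-\cos y}{\delta^2}+\Gamma_1\frac{\sin y}\delta
+\big(\Gamma-\tfrac12\Gamma_2\xi^2-\Gamma_1\xi\big)^\sharp .
\]
This function is $C^2$ across the edges. The operator
$\partial_\xi^3+\delta^2\partial_\xi$ annihilates its trigonometric part.
Proposition~\ref{spec}(c) and Lemma~\ref{app}(b) give
\[
\bar H^3(\bg^\sharp)'=\tilde\Gamma+\OO(\delta\rho^3\ee),\qquad
\tilde\Gamma'''+\delta^2\tilde\Gamma'=(\Gamma''')^\sharp
+\OO(\delta|\log\delta|\rho^{-2}\ee).
\]
In the same way,
\[
(3\bar V-1)(\bg^\sharp)'=((3V-1)\bg')^\sharp+\OO(\delta\rho^{-3}\ee),\qquad
\ip{\bar H\bar V}{(\bg^\sharp)'}=\ip{HV}{\bg'}+\OO(\delta|\log\delta|).
\]
Integrate $\ip{w'}{\tilde\Gamma}$ by parts and use (\ref{adj}). The expression
in the lemma becomes
\[
\ip{w'}{\OO(\delta\rho^3\ee)}+\ip v{\OO(\delta|\log\delta|\rho^{-2}\ee)} .
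\]
By Lemma~\ref{struct} this is at most $C\delta^{1/2}\|v\|$. Leibniz's rule
gives the corresponding bound in $\ZZ_{3/8+1/2}$.
\end{proof}

\begin{proposition}\label{inv}
There is a linear operator $\mathcal S:\YY_{7/16}\to\XX$, with norm at most
$C(\eta_0)$, such that $\PP_0\mathcal Sf=f$ for $a\ge1$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\eta_0$. Put $q=\ip f{\bg^\sharp}$.
Then $\|q\|_{\ZZ_{7/16}}\le C\|f\|_{\YY_{7/16}}$. Bring $\bN$ to triangular
form and apply Lemma~\ref{center} $N$ times. Since $2N\e\le1/16$, we obtain a
solution $z\in\ZZ_{3/8}$ of $\delta z_a=\bN z+q$. It is unique, and therefore
real. With $\vartheta$ as above,
\[
\delta(\vartheta z)_a=\bN\vartheta z+q+\tilde q,\qquad
\tilde q=(\vartheta-1)q+\delta\vartheta_az,
\]
and $\tilde q$ is supported in $[0,1]$. Use Proposition~\ref{stab} to solve
\[
\PP u=f+(\be^\sharp)'\cdot(\tilde q+\Lambda\vartheta z),
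\]
and put $\mathcal S_0f=u$ and $\Delta=\ip v{\bg^\sharp}-\vartheta z$. Then
\[
\PP_0u=f+(\be^\sharp)'\cdot(\tilde q-\Lambda\Delta).
\]
The matrix $(\ip{(e_i^\sharp)'}{g_j^\sharp})$ is the identity plus
$\OO(\delta)$. So Lemma~\ref{proj} gives
\[
\|\delta\Delta_a-(\bN-\Lambda)\Delta\|_{\ZZ_{7/8}}\le C\|f\|_{\YY_{7/16}} .
\]
Now $\Delta=0$ for $a\le0$, and $\Lambda\ge|\bN|+1$. Divide by $\delta$,
differentiate $k$ times and multiply by $\partial_a^k\Delta$. The commutators
again gain $\eta_0$, and we obtain
$\|\Delta\|_{\ZZ_{7/8}}\le C\|f\|_{\YY_{7/16}}$. Thus the operator
$\mathcal Uf=\Lambda(\be^\sharp)'\cdot\Delta$ has norm at most
$Cd_0^{7/16}\le\frac12$ on $\YY_{7/16}$. Take
$\mathcal S=\mathcal S_0\sum_{i\ge0}\mathcal U^i$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
For $\hat u\in\mathcal K$, construct $\delta$, $\bar h$, $r$ and $\mathcal S$
as above, and put
\[
\mathcal T\hat u=-\mathcal S\big(\vartheta r+n(\hat v)'\big),\qquad
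\hat v=\delta^{-2}\hat u .
\]
Lemma~\ref{app}(c) gives $\|r\|_*\le C\delta$, with the corresponding bounds
for time derivatives. Hence $\|\vartheta r\|_{\YY_{7/16}}\le Cd_0^{1/16}$.

Each term of $n(v)$ is a multiple of one of the three terms of $j(v)$, times
at least one factor $\mu$ or $v/\bar H$. Each such factor gains $d^{3/8}$, by
the supremum part of the $\XX$ norm. The terms of $j(v)$ have norm at most
$C\|v\|$ in $L^2(\rho^{-6}d\xi)$, and the weight $\varpi$ costs at most
$\delta^{-1/4}$. So $n(\hat v)'$ is bounded in $\YY_{1/2}$, and its norm in
$\YY_{7/16}$ is at most $Cd_0^{1/16}$. Therefore $\mathcal T$ maps
$\mathcal K$ into itself when $d_0$ is small.

Give $\mathcal K$ the topology in which all $a$-derivatives converge in
$C^2(\T_X)$, locally uniformly in $a$. Then $\mathcal K$ is compact and
convex. If a sequence $\hat u$ converges, then the coefficients and $r$
converge locally. Also $n(\hat v)$ converges weakly, since it is affine in
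$\hat u_{yyy}$. The linear problems that define $\mathcal S_0$ have uniformly
bounded solutions, unique in their spaces. So these solutions converge as
well. The Neumann series converges uniformly, and hence $\mathcal T$ is
continuous. By the Schauder--Tychonoff theorem it has a fixed point $u$.

This $u$ solves (\ref{fix}) for $a\ge1$. Since $|v|\le Cd^{3/8}\rho$, the
function $h=\bar h+u$ satisfies $h\asymp\delta^2\rho^2\asymp Q+\delta^2$. So
$h$ is a positive solution of (\ref{frame}) with area $2\pi$. It is smooth in
$a$ with values in $H^3$, and the equation then makes it smooth in $y$.

Given a large $t_0$, take $d_0=t_0^{-1/3}$ and define
\[
t(a)=t_0+\int_1^a\delta^{-3}(1+\mu)\,da .
\]
Since $|\mu|\le Cd^{3/8}$, we have $t\asymp\delta^{-3}\asymp t_0e^{3\beta a}$.
In the variables $(x,t)$ we obtain a solution of (\ref{evolve}) for all
$t\ge t_0$. This proves (\ref{m1}) and the first part of (\ref{m3}). Also
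$\dot a/\delta^3\to1$, so (\ref{m4}) follows from Lemma~\ref{app}(b).

Sobolev's inequality in $a$, applied with the terms $k=0,1$ of $\|u\|_\XX$,
gives $\|v\|\le Cd^{7/8}/\eta\le d^{3/4}$ at every time. By
Lemma~\ref{struct}, $\|u\|_{H^1(\T_X)}\le C\delta\|v\|\le C\delta^{7/4}$. From
the definition of $\bar h$ we have $|\bar h-Q|\le C\delta^2$ and
$|(\bar h-Q)_y|\le C\delta(1+|\xi|)^{-2}+C\delta^2$. Thus
$\|h-Q\|_{H^1(\T_X)}\le C\delta^{3/2}$, which is (\ref{m2}).

Finally, the dissipation in (\ref{diss}) equals
\[
\delta^5\int(\bar H+v)^3\big(\bar V/\bar H^2+w'\big)^2 .
\]
We have $\int\bar V^2/\bar H\asymp1$ and $\int\rho^6w'^2\le d^{3/2}$. So the
dissipation is comparable to $\delta^5\asymp t^{-5/3}$. By (\ref{m2}),
$\E(h)\to\E(Q)$. Integrating from $t$ to $\infty$ gives the second part of
(\ref{m3}).\qed

\subsection{Proof of Corollary~\ref{cor}}
The rescaling $h\mapsto\lambda h(\sqrt{\mathcal B}x,\lambda^3\mathcal B^2t)$
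and a translation reduce us to $\mathcal B=1$ and the droplet
$Q(\cdot-a(t_0))$. By (\ref{m2}), $h(\cdot,t_0)$ lies in any prescribed
neighborhood of this droplet once $t_0$ is large. Since $a(t)$ is continuous
and tends to infinity, it takes every value modulo $X$ at arbitrarily late
times. So by (\ref{m2}) the $\omega$-limit set is exactly the set of
translates of $Q$.\qed

\section{Conclusions and Future Directions}
Energy levels restrict the shapes that a thin film can approach. For the
no-slip equation (\ref{evolve}) we have shown that they do not force
convergence. The finite amount of energy stored in an arbitrarily thin film
can carry a droplet an infinite distance. Any general convergence or stability
theorem for droplets must therefore be stated up to translation.

\subsection*{Future directions}
We have constructed particular solutions, and have not shown that perpetual
sliding occurs for an open set of data. The first step would be to decide
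whether $N=0$ in Proposition~\ref{spec}, that is, whether the pair of edge
profiles is spectrally stable.

It is also natural to ask about other power laws. Formally, the same balance
holds for $n>5/2$ and $n\le m<n+2$, and gives a film of thickness
$t^{-2/(2n-3)}$. Our proof does not cover this range, since it uses $n=3$ in
(\ref{sys}) and $m=n=3$ in (\ref{mob}).

\end{document}
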